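\documentclass[a4paper,11pt]{article}
\usepackage{mathtools,amssymb,amsthm,booktabs}
\usepackage[margin=26mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\GG}{\mathcal G}
\newcommand{\av}[1]{\langle #1\rangle}
\title{Complex space forms and the nonexistence of\\ ramified ball quotient structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that, for $n\ge4$, projective space $\PP^n$ is not the quotient of the complex ball by a cocompact lattice.
More generally, in these dimensions every Galois cover from a compact complex hyperbolic manifold onto a complex space form is unramified.
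No arithmeticity is assumed, and the branch divisor is arbitrary.
The proof compares the curvature of the target with the invariant theory of the stabilizers along their fixed curves.
For projective space we also use an integrality property of the automorphic degree, and for $\PP^4$ the Hodge index theorem on fixed surfaces.
\end{abstract}

\section{Introduction}

Let $\BB^n$ be the complex ball.
A \emph{complex space form} is a compact K\"ahler manifold of constant holomorphic sectional curvature.
It is therefore $\PP^n$, a flat manifold, or a \emph{complex hyperbolic manifold}, that is, a quotient of $\BB^n$ by a torsion-free cocompact lattice.
Our main result is the following.

\begin{theorem}\label{main}
Let $Y$ be a compact complex hyperbolic manifold of dimension $n\ge4$, and let $\GG$ be a finite group of automorphisms of $Y$.
If $X=Y/\GG$ is biholomorphic to a complex space form, then $\GG$ acts freely.
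\end{theorem}

A cocompact lattice has a torsion-free normal subgroup of finite index, so the theorem has the following consequence.

\begin{corollary}\label{cor}
Let $n\ge4$, and let $\Gamma\subset\mathrm{PU}(1,n)$ be any cocompact lattice.
Then $\BB^n/\Gamma$ is isomorphic neither to $\PP^n$ nor to an abelian variety.
If it is isomorphic to a complex hyperbolic manifold, then $\Gamma$ is torsion-free.
\end{corollary}

Both $\PP^1$ and $\PP^2$ are compact ball quotients, by Poincar\'e and by Deligne--Mostow \cite{DM}.
Uluda\u g \cite{Uludag} gave further structures on $\PP^2$, and Tan \cite{Tan} classified those whose branch curves are smooth and pairwise transverse.
In higher dimension, Nakano and Matsukawa \cite{NMW} showed that, for $n\ge6$, the space $\PP^n$ is not the Baily--Borel compactification of an \emph{arithmetic} ball quotient.
For cocompact lattices, Corollary~\ref{cor} removes arithmeticity and adds the dimensions four and five.
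Ramified maps between compact complex hyperbolic surfaces exist by work of Mostow and Toledo \cite{Toledo}.
Theorem~\ref{main} shows that from dimension four on no such map is a Galois cover; Stover--Toledo \cite{ST} treat cyclic covers branched along disjoint totally geodesic divisors.
We do not decide whether $\PP^3$ is a compact ball quotient, and we make no statement about lattices with cusps.

The proof is organized as follows.
Section~\ref{fixed} attaches a numerical inequality to each curve fixed by an irreducible reflection group.
The determinant identity and the projections of the inverse differential used there come from \cite{NMW,NM7}, as does the method of enlarging irreducible factors.
We reprove them for arbitrary lattices, and we bound the poles by the degrees of the invariants alone.
This settles flat and hyperbolic targets in Section~\ref{nonpositive}.
For $X=\PP^n$, Section~\ref{degree} shows that the automorphic degree is a half integer.
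It uses the formula of \cite[Proposition~7.1]{NM7} for the classes of fixed strata; integrality of Chern classes is also a tool in \cite{NMW}.
Section~\ref{five} then treats $n\ge5$, and Section~\ref{four} treats $n=4$ by intersection theory on fixed surfaces.

\section{Fixed balls and comparisons of degrees}\label{fixed}

Throughout, $n\ge4$, $\pi:Y\to X=Y/\GG$ is as in Theorem~\ref{main}, and we suppose that $\GG$ does not act freely.
Define rational classes $L,H$ on $Y$ by
\[
K_Y=(n+1)L,\qquad \pi^*K_X=-(n+1)H .
\]
The ramification divisor $M$ has class $(n+1)(L+H)$.
If $X=\PP^n$, then $H$ is the pullback of the hyperplane class, and if $X$ is flat, then $H=0$.
If $X$ is hyperbolic, then $L$ and $-H$ are represented by the equally normalized K\"ahler forms $\omega_Y$ and $\pi^*\omega_X$.
The Schwarz lemma gives $\pi^*\omega_X\le\omega_Y$, so $-L\cdot C\le H\cdot C<0$ for every curve $C$.

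\subsection{Finite stabilizers}

Since $X$ is smooth, every stabilizer $\GG_y$ is a complex reflection group.
A \emph{fixed ball} is a component $Z$ of the fixed locus of a subgroup of $\GG$, and its \emph{type} is its pointwise stabilizer $P$.
The fixed balls through $y$ correspond to the parabolic subgroups of $\GG_y$, and the codimension of $Z$ is the rank of $P$.
A group \emph{occurs} if it is the type of a fixed ball.
Fixed balls are compact and totally geodesic, so
\begin{equation}\label{chern}
c(T_Z)=(1-L)^{\dim Z+1},\qquad c(N_{Z/Y})=(1-L)^{\operatorname{rank}P}.
\end{equation}

For a reflection group $P$ with degrees $d_i$, let $N(P)=\sum(d_i-1)$ be its number of reflections, and let $h_k(P)$ be the sum of its $k$ largest degrees.
The group $G(m,p,r)$ has degrees $m,2m,\ldots,(r-1)m,rm/p$.
It includes $B_r=G(2,1,r)$ and $D_r=G(2,2,r)$, and $D_3=A_3$.
Table~\ref{parabolic} lists the irreducible groups of rank at least four and their irreducible parabolic subgroups of corank one \cite[Appendix~C]{OT}, \cite{KT}.
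A number in brackets is the order of the group induced on the fixed line by its stabilizer.
The groups $H_3$ and $G_{25}$ have degrees $2,6,10$ and $6,9,12$.

\begin{table}[htbp]
\centering\small
\begin{tabular}{lll}
\toprule
Group & Degrees & Irreducible parabolic subgroups of corank one\\
\midrule
$A_n$ & $2,\ldots,n+1$ & $A_{n-1}$\\
$G(m,p,n)$, $m\ge2$ & as above & $A_{n-1}$, $G(m,p,n-1)\ [m]$\\
$F_4$ & $2,6,8,12$ & $B_3$\\
$H_4$ & $2,12,20,30$ & $A_3$, $H_3$\\
$G_{29}$ & $4,8,12,20$ & $A_3$, $B_3$, $G(4,4,3)\ [4]$\\
$G_{31}$ & $8,12,20,24$ & $A_3$, $G(4,2,3)\ [4]$\\
$G_{32}$ & $12,18,24,30$ & $G_{25}\ [6]$\\
$G_{33}$ & $4,6,10,12,18$ & $A_4$, $D_4\ [6]$, $G(3,3,4)$\\
$G_{34}$ & $6,12,18,24,30,42$ & $A_5$, $D_5$, $G(3,3,5)$, $G_{33}$\\
$E_6$ & $2,5,6,8,9,12$ & $A_5$, $D_5$\\
$E_7$ & $2,6,8,10,12,14,18$ & $A_6$, $D_6$, $E_6$\\
$E_8$ & $2,8,12,14,18,20,24,30$ & $A_7$, $D_7$, $E_7$\\
\bottomrule
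\end{tabular}
\caption{Irreducible reflection groups of rank at least four.}
\label{parabolic}
\end{table}

\subsection{The inverse differential}

Let $Z$ be a fixed ball of positive dimension and type $P$.
Below, $Z'$ runs over the fixed balls of codimension one in $Z$, and $P'$ is the type of $Z'$.
The divisor $M$ contains each mirror once for each reflection fixing it.
A mirror containing $Z$ restricts to $-L$, and the other mirrors cut $Z$ transversally.
Hence
\begin{equation}\label{det}
(n+1)(L+H)+N(P)L=\sum_{Z'}\bigl(N(P')-N(P)\bigr)Z'\qquad\text{on }Z .
\end{equation}
If $P$ is irreducible, then $P'$ is either irreducible or the product of $P$ and a cyclic group $\mu_b$.

\begin{lemma}\label{rows}
Suppose that $P$ is irreducible, and let $1\le k\le\operatorname{rank}P$.
Put $\kappa=k$ if $X=\PP^n$, and $\kappa=k+1$ otherwise.
If $C\subset Z$ is a smooth curve contained in no $Z'$, then
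\begin{equation}\label{row}
\sum_{P'\ \mathrm{irreducible}}\bigl(h_k(P')-h_k(P)\bigr)Z'\cdot C\ \ge\ h_k(P)\,L\cdot C+\kappa\,H\cdot C .
\end{equation}
\end{lemma}

\begin{proof}
By Schur's lemma and \eqref{chern}, $N_{Z/Y}=\mathcal N\otimes V$, where $V$ is the reflection representation of $P$ and $\mathcal N$ is a line bundle of class $-L$.
Linear projection in the ball identifies a neighborhood of $Z$ with a neighborhood of the zero section of $N_{Z/Y}$.
Thus a basic invariant $f_j$ of degree $d_j$ is a $P$-invariant function near $Z$ with values in $\mathcal N^{d_j}$.
Where the stabilizer is $P$, it descends to a local coordinate of $X$.
Its differential is then a section $df_j$ of $\pi^*\Omega_X\otimes\mathcal N^{d_j}$ over $Z\setminus\bigcup Z'$.

At a general point of $Z'$, let $u$ be the linear coordinate normal to $Z'$ in $Z$, and let $F_i$ be basic invariants of $P'$, of degrees $d_i'$.
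Each $F_i$ is a weighted homogeneous polynomial in $u$ and the $f_j$.
Along $Z$ we therefore have
\[
dF_i=a_{i0}u^{d_i'-1}du+\sum_ja_{ij}u^{d_i'-d_j}df_j
\]
with a constant matrix $(a_{ij})$.
This matrix is invertible, because both systems give coordinates on $X$ where $u\ne0$.
Hence
\begin{equation}\label{inverse}
df_j=\sum_ib_{ji}u^{d_j-d_i'}dF_i
\end{equation}
with constants $b_{ji}$.
The wedge product of the $df_j$ for the $k$ largest degrees thus has a pole of order at most $h_k(P')-h_k(P)$.
It has no pole if $P'=P\times\mu_b$.
By Hartogs's theorem, it defines a map from $\pi^*\bigwedge^kT_X$ to a line bundle on $Z$ of class $\sum(h_k(P')-h_k(P))Z'-h_k(P)L$, where the sum is over irreducible $P'$.
This map is nonzero on $C$.

Finally, the twist of $\pi^*\bigwedge^kT_X$ by $-\kappa H$ is nef.
On $\PP^n$ it is globally generated, and in the flat case it is unitary flat.
In the hyperbolic case, the curvature of $T_X$ in a unit direction has eigenvalues $-2,-1,\ldots,-1$ relative to $\omega_X$, so the twist is Griffiths semipositive.
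\end{proof}

\begin{lemma}\label{growth}
Every irreducible group that occurs is a parabolic subgroup of an irreducible group of rank $n$ that occurs.
In particular, some irreducible group of rank $n$ occurs.
\end{lemma}

\begin{proof}
It suffices to show that, if $P$ is irreducible and $\dim Z>0$, then some $P'$ is irreducible.
Suppose not, and take a general complete intersection curve $C\subset Z$.
Since $h_1(P)\ge2$, inequality \eqref{row} with $k=1$ forces $X$ to be hyperbolic and $(L+H)\cdot C=0$.
Then $\pi$ is isometric along $C$.
By \eqref{det}, $C$ meets some $Z'$, and it does so transversally.
At such a point $d\pi$ vanishes on the normal space of $Z'$ and does not increase lengths.
It therefore strictly shortens the tangent vector of $C$, a contradiction.
\end{proof}

\subsection{The comparison on a fixed curve}

Let $C$ be a fixed curve of irreducible type $P$.
The \emph{upper groups} of $C$ are the irreducible stabilizers of rank $n$ of its points.
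Put $r=H\cdot C/L\cdot C$.
Choose $k$, and choose $\rho>0$ such that $N(W)-N(P)\ge\rho\,(h_k(W)-h_k(P))$ for every upper group $W$.
Then \eqref{det} and \eqref{row} give
\begin{equation}\label{Phi}
\Phi(r):=\rho\,\bigl(h_k(P)+\kappa r\bigr)-N(P)-(n+1)(1+r)\le0,
\end{equation}
where $\kappa=k$ for $r\ge0$ and $\kappa=k+1$ for $r\le0$.
The function $\Phi$ is affine on $[-1,0]$ and on $[0,\infty)$.
Table~\ref{values} gives its values when the upper groups are among those listed.

\begin{table}[htbp]
\centering\small
\begin{tabular}{cllccccccc}
\toprule
$n$ & $P$ & Upper groups & $N(P)$ & $k$ & $h_k$ & $\rho$ & $\Phi(-1)$ & $\Phi(0)$ & $\Phi(2)$\\
\midrule
4 & $G_{25}$ & $G_{32}$ & 24 & 1 & 12 & $28/9$ & $64/9$ & $25/3$ & $41/9$\\
4 & $G(4,2,3)$ & $G(4,2,4),G_{31}$ & 15 & 1 & 8 & $45/16$ & $15/8$ & $5/2$ & $-15/8$\\
4 & $G(4,4,3)$ & $G(4,4,4),G_{29}$ & 12 & 1 & 8 & $7/3$ & 2 & $5/3$ & $-11/3$\\
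4 & $H_3$ & $H_4$ & 15 & 1 & 10 & $9/4$ & 3 & $5/2$ & $-3$\\
4 & $B_3$ & $B_4,F_4$ & 9 & 1 & 6 & $5/2$ & 1 & 1 & $-4$\\
5 & $G(3,3,4)$ & $G(3,3,5),G_{33}$ & 18 & 1 & 9 & 3 & 3 & 3 & $-3$\\
6 & $G_{33}$ & $G_{34}$ & 45 & 1 & 18 & $27/8$ & 9 & $35/4$ & $3/2$\\
6 & $D_5$ & $D_6,E_6$ & 20 & 2 & 14 & $16/7$ & $36/7$ & 5 & $1/7$\\
7 & $E_6$ & $E_7$ & 36 & 1 & 12 & $9/2$ & 9 & 10 & 3\\
8 & $E_7$ & $E_8$ & 63 & 1 & 18 & $19/4$ & 13 & $27/2$ & 5\\
\midrule
4 & $A_3$ & $A_4,D_4$ & 6 & 2 & 7 & 2 & 2 & 3 & 1\\
\bottomrule
\end{tabular}

\medskip
\begin{tabular}{cllcccc}
\toprule
$n$ & $P$ & Upper group & $\rho$ ($k=1$) & $\Phi(-1)$ & $\Phi(0)$ & $\Phi(2)$\\
\midrule
$\ge5$ & $B_{n-1}$ & $B_n$ & $n-\frac12$ & $n^2-3n+1$ & $n^2-2n-1$ & $n^2-2n-4$\\
$\ge5$ & $D_{n-1}$ & $D_n$ & $n-1$ & $(n-1)(n-4)$ & $n^2-4n+1$ & $n^2-4n-3$\\
$\ge5$ & $A_{n-1}$ & $A_n$ & $n$ & $\frac12n(n-3)$ & $\frac12(n+1)(n-2)$ & $\binom n2-3$\\
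\bottomrule
\end{tabular}
\caption{Values of the function $\Phi$.}
\label{values}
\end{table}

\section{Flat and hyperbolic targets}\label{nonpositive}

\begin{proposition}\label{negative}
The manifold $X$ is neither flat nor hyperbolic.
\end{proposition}

\begin{proof}
Otherwise $-1\le r\le0$ on every curve.
All values $\Phi(-1)$ and $\Phi(0)$ in Table~\ref{values} are positive, so none of the listed curves exists.
Apply the first ten rows in order.
By Table~\ref{parabolic}, each row lists every upper group not already excluded.
This excludes all exceptional groups of rank $n$, and $B_4$ when $n=4$.

A fixed curve of type $G(m,p,n-1)$ with $m\ge3$ now has only the upper group $G(m,p,n)$.
Take $k=1$ and $\rho=n-1+1/p-1/m$.
If $p=1$, then $\rho h_1(P)-N(P)=m\binom n2$, which exceeds both $2\rho$ and $n+1$.
If $p>1$, then $h_1(P)=m(n-2)$, $\rho\ge n-1$, and $N(P)\le(n-1)(m(n-1)/2-1)$.
Hence
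\[
\Phi(-1)\ge(n-1)\Bigl(\frac{m(n-3)}2-1\Bigr)>0,\qquad
\Phi(0)\ge\frac{m(n-1)(n-3)}2-2>0 .
\]
So these groups do not occur.
The last four rows exclude $B_n$, $D_n$ and $A_n$, contrary to Lemma~\ref{growth}.
\end{proof}

\section{Chern classes and the automorphic degree}\label{degree}

From now on $X=\PP^n$.
The $\GG$-invariant rational cohomology of $Y$ is generated by $H$.
Thus $L=\lambda H$ for a positive rational number $\lambda$, and $r=1/\lambda$ on every curve.
For a type $P$, put
\[
z(P)=\frac1{|\GG|}\sum_{Z\text{ of type }P}H^{\dim Z}\cdot Z
=\frac1{|P|}\deg\Bigl(\bigcup_{Z\text{ of type }P}\pi(Z)\Bigr).
\]
Let $b(P)=\prod(d_i-1)$.
This is the number of elements of $P$ with no nonzero fixed vector in the reflection representation \cite{ShT}.

\begin{lemma}\label{burnside}
For $0\le k\le n$, one has $\sum_{\operatorname{rank}P=k}b(P)z(P)=\binom{n+1}k(1+\lambda)^k$.
\end{lemma}

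\begin{proof}
We follow \cite[Proposition~7.1]{NM7}.
Denote the left side by $C_k$.
The inverse image $Y_k$ of a general $\PP^k$ is transverse to all fixed balls.
The average of $\chi(Y_k^g)$ over $g\in\GG$ equals $\chi(\PP^k)=k+1$.
By \eqref{chern} and adjunction, this says that the coefficient of $x^k$ in
\[
(1+x)^{k-n}\sum_sC_sx^s(1-\lambda x)^{n+1-s}
\]
is $k+1$.
These equations determine the $C_s$ recursively.
The stated values solve them, since they make the sum equal to $(1+x)^{n+1}$ modulo $x^{n+1}$.
\end{proof}

For a fixed curve $C$ of irreducible type $P$, let $\overline C$ be its quotient by its stabilizer in $\GG$.
This is the normalization of $\pi(C)$.
Let $g$ be its genus, let $d=\deg\pi(C)$, and put $t=\lambda d$.
For a point $y$ of $\overline C$ with stabilizer $W_y\ne P$, let $e_y$ be the ramification index of $C\to\overline C$.
Equation \eqref{det} and the Riemann--Hurwitz formula give
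\begin{equation}\label{curve}
(n+1)d+(N(P)+n+1)t=\sum_y\frac{N(W_y)-N(P)}{e_y},\qquad
2t=2g-2+\sum_y\Bigl(1-\frac1{e_y}\Bigr).
\end{equation}
In \eqref{row}, each point $y$ is likewise counted with weight $1/e_y$.
A point with stabilizer $P\times\mu_b$ contributes $1-1/b$ to both sums in \eqref{curve}.
We write $\sigma$ for the total contribution of these points, so $\sigma=0$ or $\sigma\ge1/2$.
When all reflections have order two, we write $\sigma=s/2$.

\subsection{Monomial groups and the group $G_{32}$}

\begin{lemma}\label{monomial}
Let $m\ge3$ and $(m,p,n)\ne(3,3,4)$.
No fixed curve of type $G(m,p,n-1)$ has $G(m,p,n)$ as its only upper group.
\end{lemma}

\begin{proof}
The group $G(m,p,n-1)$ has a unique system of imprimitivity \cite[Section~2]{Cohen}.
So its basic invariant $f=(x_1\cdots x_{n-1})^{m/p}$ is determined up to a scalar.
At a point with stabilizer $G(m,p,n)$, the product $u^{m/p}f$ is invariant, and $df$ has a pole of order $m/p$.
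Let $R$ count these points on $\overline C$, and put $\ell=mt>0$.
The proof of Lemma~\ref{rows}, applied to $df$, gives $R\ge(n-1)\ell+pd$.
Equations \eqref{curve} become
\[
(m-1)R+m\sigma=2\ell+2m(1-g),\qquad
(n+1)d=2-2g+\sum_{j=1}^{n-2}(R-j\ell)+\frac{R-(n-1)\ell}p .
\]
The first forces $g=0$ and $(m-1)pd<2m$, so $pd\le2$.
The second then gives
\[
\bigl(n-(n-2)p\bigr)d\ge2+\tbinom{n-1}2\ell .
\]
Hence $p=1$, $d=2$, and $\ell\le2/3$.
Since $R\ge3$, we get $m\sigma\le2\ell+3-m\le4/3$, so $\sigma=0$.
Then $2\ell$ is an integer, so $\ell=1/2$ and $n=4$.
The second equation now reads $10=3R-1$, which is impossible.
\end{proof}

Thus the only groups $G(m,p,n)$ with $m\ge3$ that can occur are $G(3,3,4)$, $G(4,2,4)$, $G(4,4,4)$, $G(3,3,5)$ and $G(3,3,6)$.
The last two occur only together with $G_{33}$ and $G_{34}$, respectively.
By Lemma~\ref{growth}, every reflection has order two, unless $n=4$ and $G_{32}$ occurs, in which case the orders are two and three.

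\begin{lemma}\label{g32}
If $n=4$, then neither $G_{32}$ nor $G(3,3,4)$ occurs.
\end{lemma}

\begin{proof}
On a fixed curve of type $G_{25}$, let $R\ge1$ count the points with stabilizer $G_{32}$.
Put $w=6\sigma\in3\ZZ_{\ge0}+4\ZZ_{\ge0}$.
Equations \eqref{row} and \eqref{curve} give $d\le12(1-g)-2R-w$, so $g=0$, and then $20d=116-11R-9w$.
Reduction modulo $20$ gives $w=R+4$ and $d=4-R$, whence $R\le2$.
Since $w\ne5$, we obtain $R=d=2$, and $\overline C$ maps isomorphically onto a conic.
But $e_y=6$ and every degree of $G_{32}$ is at least $12$, so this map is not an immersion.

Now all reflections have order two.
On a fixed curve of type $G(3,3,3)$, let $R$ count the points with stabilizer $G(3,3,4)$.
Then \eqref{curve} gives $15d=42(1-g)-5R-9s$.
Hence $g=0$ and $s\equiv3\pmod5$, so $15d\le15-5R$ and $R=0$.
\end{proof}

\subsection{Integrality}

All reflections now have order two.
By \eqref{chern}, counting ordered pairs of distinct mirrors gives
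\begin{equation}\label{pairs}
(n+1)(1+\lambda)\bigl(n+1+(n+2)\lambda\bigr)=\sum_{\operatorname{rank}P=2}N(P)\bigl(N(P)-1\bigr)z(P).
\end{equation}

\begin{proposition}\label{half}
The number $2\lambda$ is a positive integer. In particular, $0<r\le2$.
\end{proposition}

\begin{proof}
Suppose that $n\le6$.
The reduced branch divisor has degree $2(n+1)(1+\lambda)$, so the denominator of $2\lambda$ divides $n+1$.
The types of rank two are dihedral, except possibly $G(4,2,2)$ when $n=4$.
The ratio $N(P)(N(P)-1)/|P|$ is $(m-1)/2$ for $I_2(m)$ and $15/8$ for $G(4,2,2)$.
Thus \eqref{pairs} lies in $\frac18\ZZ$, and in $\frac12\ZZ$ if $n=5$.
If an odd prime divided the denominator of $\lambda$, the left side would have valuation $-1$ at that prime.
If $n=5$ and $4$ divided the denominator, it would have $2$-adic valuation $-3$.
Both are impossible.

Suppose that $n\ge7$.
By Lemmas~\ref{growth} and~\ref{monomial}, all stabilizers are real reflection groups.
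The M\"obius function of the mirror arrangement then takes the value $(-1)^{\operatorname{rank}P}b(P)$ at the fixed space of $P$ \cite{OT}.
Let $X^\circ$ be the complement of the branch divisor.
M\"obius inversion, \eqref{chern} and Lemma~\ref{burnside} give
\[
(-1)^n\chi(X^\circ)=\sum_{k=0}^n(n+1-k)\binom{n+1}k(1+\lambda)^k\lambda^{n-k}=(n+1)(1+2\lambda)^n .
\]
This is an integer.
Since $2^n>n+1$, the denominator of $2\lambda$ is one.
\end{proof}

\section{Projective spaces of dimension at least five}\label{five}

\begin{lemma}\label{g33}
If $n=5$, then $G_{33}$ does not occur.
\end{lemma}

\begin{proof}
If it does, the row for $G(3,3,4)$ in Table~\ref{values} gives $r\ge1$, so $\lambda\in\{1/2,1\}$.
Take a fixed curve of type $D_4$ through a point with stabilizer $G_{33}$.
Let $U$ and $R\ge1$ count its points with stabilizers $D_5$ and $G_{33}$.
Equations \eqref{curve} give
\[
12d=36(1-g)-U-4R-8s,\qquad 12t=12(g-1)+3U+5R+3s .
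\]
Hence $g=0$.
Since $12t\in\{6d,12d\}$, the number $R$ is divisible by three.
The possibilities for $(R,d,s)$ are $(3,1,0)$, $(3,1,1)$, $(3,2,0)$ and $(6,1,0)$.
They give $12t=39,18,3,18$, and none of these is $6d$ or $12d$.
\end{proof}

\begin{proposition}\label{large}
We have $n=4$.
\end{proposition}

\begin{proof}
Let $n\ge5$.
By Proposition~\ref{half}, a row of Table~\ref{values} with $\Phi(0)>0$ and $\Phi(2)>0$ describes no fixed curve.
The rows for $G_{33}$, $D_5$, $E_6$ and $E_7$ successively exclude $G_{34}$, $E_6$, $E_7$ and $E_8$ as stabilizers of rank $n$.
Lemma~\ref{g33} excludes $G_{33}$, and Lemma~\ref{monomial} then excludes all $G(m,p,n)$ with $m\ge3$.
The last three rows exclude $B_n$, $D_n$ and $A_n$, contrary to Lemma~\ref{growth}.
\end{proof}

\section{The projective space of dimension four}\label{four}

The remaining irreducible groups of rank four are
\[
G(4,2,4),\quad G_{31},\quad H_4,\quad G(4,4,4),\quad G_{29},\quad B_4,\quad F_4,\quad A_4,\quad D_4 .
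\]
We exclude them in this order.

\subsection{Intersection numbers on a fixed surface}

Put $c(W)=\sum_i(d_i-1)(d_i-2)$ for a reflection group $W$ with degrees $d_i$.
In rank two, $c=N(N-1)-2b$.
In general, $c(W)$ is the sum of $c(P)$ over the parabolic subgroups $P$ of rank two.
Indeed, the corresponding sum of $N(P)(N(P)-1)$ is $N(W)(N(W)-1)$, and that of $b(P)$ is the second elementary symmetric function of the $d_i-1$ \cite{ShT}.
Lemma~\ref{burnside} and \eqref{pairs} give
\begin{equation}\label{cglobal}
\sum_{\operatorname{rank}P=2}c(P)z(P)=5(1+\lambda)(1+2\lambda).
\end{equation}

Let $S$ be a fixed surface of irreducible type $P$, and put $\delta=\deg\pi(S)$.
We divide all intersection numbers on $S$ by $H^2\cdot S$, and write them as $\av{\,\cdot\,}$.
Similarly, $\av W$ is the number of points of $S$ with stabilizer $W$, divided by $H^2\cdot S$.
A fixed curve in $S$ has normal bundle of class $-L$.
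So if a reduced sum $D$ of fixed curves has $a_y$ branches at $y$, then
\begin{equation}\label{self}
D\cdot(D+L)=\sum_ya_y(a_y-1).
\end{equation}

\begin{lemma}\label{surface}
Let $C$ run over the fixed curves in $S$, with types $P_C$, and let $y$ run over the fixed balls of dimension zero in $S$.
Put $\gamma(y)=c(\GG_y)-c(P)-\sum_{C\ni y}(c(P_C)-c(P))$.
Then
\[
5(1+\lambda)(1+2\lambda)=c(P)\lambda^2-\lambda\sum_C\bigl(c(P_C)-c(P)\bigr)\av{CH}+\frac1{H^2\cdot S}\sum_y\gamma(y).
\]
\end{lemma}

\begin{proof}
Form the sum of the classes of all fixed surfaces $Z$, each weighted by the value of $c$ at its type.
This class is $\GG$-invariant, so it equals $5(1+\lambda)(1+2\lambda)H^2$ by \eqref{cglobal}.
Intersect it with $S$.
All intersections are clean.
By \eqref{chern} and the excess intersection formula, $Z=S$ contributes $L^2\cdot S$, a common curve $C$ contributes $-L\cdot C$, and an isolated common point contributes $1$.
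The total weights of these contributions are $c(P)$, $c(P_C)-c(P)$ and $\gamma(y)$.
\end{proof}

Let $E$ be the sum of the fixed curves of type $P\times A_1$ in $S$; they have $c(P_C)=c(P)$.
Table~\ref{points} gives the data at the points with irreducible stabilizer; the branch numbers follow from \cite[Appendix~C]{OT}.
A point with stabilizer $P'\times A_1$, with $P'$ irreducible, lies on one curve of type $P'$ and on one branch of $E$, and it has $\gamma=0$.
A point with stabilizer $P\times Q$, with $Q$ of rank two, lies on $N(Q)$ branches of $E$, and it has $\gamma=c(Q)$.
We put $w=\sum_Qc(Q)\av{P\times Q}\ge0$.
For the groups $Q$ that can occur, $N(Q)(N(Q)-1)\ge\frac53c(Q)$.
The factor $\frac53$ improves to $2$ once $I_2(5)$ is excluded.

\begin{table}[htbp]
\centering\small
\begin{tabular}{lcllcc}
\toprule
$P$ & $c(P)$ & Stabilizer & Curves of irreducible type, $c(P_C)-c(P)$ & Branches of $E$ & $\gamma$\\
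\midrule
$G(4,2,2)$ & 12 & $G(4,2,4)$ & two of type $G(4,2,3)$, 56 & 4 & 76\\
 & & $G_{31}$ & six of type $G(4,2,3)$, 56 & 0 & 652\\
$I_2(5)$ & 12 & $H_4$ & five of type $H_3$, 80 & 5 & 852\\
$B_2$ & 6 & $B_4$ & two of type $B_3$, 20 & 2 & 22\\
 & & $F_4$ & four of type $B_3$, 20 & 0 & 86\\
 & & $G(4,4,4)$ & two of type $G(4,4,3)$, 44 & 4 & 70\\
 & & $G_{29}$ & four of type $B_3$, two of type $G(4,4,3)$ & 0 & 326\\
\bottomrule
\end{tabular}
\caption{Points with irreducible stabilizer on a fixed surface.}
\label{points}
\end{table}

In each case below, $D$ is a specified sum of fixed curves in $S$, and we put
\[
x=\av{DH},\qquad q=\av{D^2}.
\]
The Hodge index theorem gives $q\le x^2$.

\subsection{The group $G_{31}$}

\begin{lemma}\label{g31}
Neither $G(4,2,4)$ nor $G_{31}$ occurs.
\end{lemma}

\begin{proof}
Otherwise there is a fixed curve of type $G(4,2,3)$.
Table~\ref{values} gives $r\ge8/7$, so $\lambda=1/2$.
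On any such curve, let $U,R$ count the points with stabilizers $G(4,2,4),G_{31}$.
Equations \eqref{curve} read
\[
60d=13U+45R+2s,\qquad 4d=8(g-1)+3U+3R+2s .
\]
They imply $8U+7s=30(1-g)$.
So either $U=s=0$, or $U=s=2$ and $4d=3R+2$, in which case $d\ge2$.
In both cases $U+s/2\le3d/2$.

Take $S$ of type $G(4,2,2)$, and let $D$ be the sum of its curves of type $G(4,2,3)$.
Then $x>0$, and \eqref{det} gives $E=\frac{21}2H-9D$, so $x\le7/6$.
The preceding bound says that $\av{DE}\le3x/2$.
Since $\av{DE}=\frac{21}2x-9q$, we get $x\le q\le x^2$, so $x\ge1$.

Put $u=\av{G(4,2,4)}$ and $v=\av{G_{31}}$.
Equation \eqref{self} and Lemma~\ref{surface} give
\begin{gather*}
q+\tfrac12x=2u+30v,\qquad \tfrac{21}2x-9q\ge8u,\qquad w=12+28x-76u-652v,\\
\av{E(E+L)}=\tfrac{231}2-\tfrac{387}2x+81q\ge12u+\tfrac53w .
\end{gather*}
Eliminating $v$ and $w$ gives $1719-3997x+2110q+760u\ge0$.
The bounds for $u$ and $q$ then give $2510x^2-5999x+3438\ge0$.
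This convex polynomial is negative at $x=1$ and at $x=7/6$, a contradiction.
\end{proof}

\subsection{The group $H_4$}

\begin{lemma}\label{h4}
The group $H_4$ does not occur.
\end{lemma}

\begin{proof}
Otherwise the row for $H_3$ in Table~\ref{values} gives $r\ge10/11$, so $\lambda\in\{1/2,1\}$.
Take $S$ of type $I_2(5)$, and let $D$ be the sum of its curves of type $H_3$.
Equation \eqref{det} gives $E=(5+10\lambda)H-10D$, so $x\le\lambda+1/2$.

We claim that $J=5D-(5\lambda+1)H$ is nef.
Let $f$ be the basic invariant of degree five.
The pole order of $df$ is the same on all components of $D$.
By \eqref{inverse}, it is $5$ or at most $1$.
In the second case the proof of Lemma~\ref{rows} would give $x\ge5\lambda+1$, which is false.
So $df$ maps $\pi^*T_X(-1)$ onto a line bundle of class $J$ outside a finite set.
This line bundle has finite base locus, which proves the claim.
With $\eta=\av{JH}$ and $\theta=\av{J^2}$, we obtain $\eta\ge0$ and $0\le\theta\le\eta^2$.

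By \eqref{self} and Lemma~\ref{surface},
\[
q+\lambda x=20\av{H_4},\qquad
5(1+\lambda)(1+2\lambda)\ge12\lambda^2-80\lambda x+\tfrac{213}5(q+\lambda x).
\]
The inequality $\theta\ge0$ reads $25q\ge10(5\lambda+1)x-(5\lambda+1)^2$.
Substitution gives $\eta<0.52$ if $\lambda=1/2$, and $\eta<0.12$ if $\lambda=1$.
Surfaces of type $A_2$ also occur, so \eqref{cglobal} gives $\frac65\delta<5(1+\lambda)(1+2\lambda)$.
Thus $\delta\le12$ and $\delta\le24$ in the two cases.

Consider the group induced on $S$ by its stabilizer.
In this group, a component of $D$ has pointwise stabilizer of order $2$, and a point of type $H_4$ has stabilizer of order $20$.
Hence $a=2\delta x$ and $R=\delta(q+\lambda x)$ are integers.

If $\lambda=1$, then $2\delta\eta=5a-12\delta$ and $2\delta\theta=50R-85a+72\delta$.
Since $2\delta\theta\le2\delta\eta^2<1$, we have $\theta=0$.
Hence $5\mid\delta$ and $\delta\le20$.
Then $2\delta\eta$ is a multiple of $5$ smaller than $5$, so $5a=12\delta$.
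This gives $50R=132\delta$, so $25\mid\delta$, a contradiction.

If $\lambda=1/2$, put $j=2\delta\eta=5a-7\delta$.
Then $0\le j\le\delta\le12$, $j\equiv3\delta\pmod5$, and
\[
0\le4\delta\theta=100R-(19j+84\delta)\le j^2/\delta\le12 .
\]
The eighteen pairs $(\delta,j)$ give the following values of $19j+84\delta$:
\begin{gather*}
187,\ 374,\ 420,\ 515,\ 561,\ 607,\ 702,\ 748,\ 794,\\
889,\ 840,\ 935,\ 1030,\ 981,\ 1076,\ 1027,\ 1122,\ 1217 .
\end{gather*}
Only $794$ and $889$ lie at most $12$ below a multiple of $100$.
They come from $(\delta,j)=(9,2)$ and $(9,7)$, and they require $6\le4/9$ and $11\le49/9$.
\end{proof}

By Lemma~\ref{growth}, the only types of rank two are now $A_1^2$, $A_2$ and $B_2$.

\subsection{The group $G_{29}$}

\begin{lemma}\label{g29}
Neither $G(4,4,4)$ nor $G_{29}$ occurs.
\end{lemma}

\begin{proof}
On a fixed curve of type $G(4,4,3)$, let $U,R$ count the points with these two stabilizers.
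Equations \eqref{row} and \eqref{curve} give
\[
d\le8(1-g)-2U-2s,\qquad 40d=136(1-g)-27U+5R-30s .
\]
Hence $g=0$, $U+s\le3$, and $U\equiv3\pmod5$.
So $U=3$, $s=0$, $d\le2$, and $R=8d-11$.
Every such curve therefore has $(d,U,R,s,t)=(2,3,5,0,2)$, and $\lambda=1$.

Take $S$ of type $B_2$ containing such a curve.
Let $F$ and $D$ be the sums of its curves of types $G(4,4,3)$ and $B_3$, and put $f=\av{FH}>0$.
The numbers just found and Table~\ref{points} give
\[
\av{F^2}=0,\qquad \av{DF}=\tfrac52f,\qquad \av{G(4,4,4)}=\tfrac3{16}f,\qquad \av{G_{29}}=\tfrac5{16}f .
\]
The class $D-\frac52H$ is orthogonal to $F$.
By the Hodge index theorem, its square is $-\nu$ with $\nu\ge0$, so $q=5x-\frac{25}4-\nu$.
Equation \eqref{det} gives $E=14H-5D-8F$.

Put $u=\av{B_4}$ and $v=\av{F_4}$.
Equation \eqref{self} and Lemma~\ref{surface} give
\begin{align*}
6x-\tfrac{25}4-\nu&=2u+12v+\tfrac{15}4f,\\
\av{DE}=\tfrac{125}4-11x-20f+5\nu&\ge4u,\\
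\av{E(E+L)}=\tfrac{215}4-20x-32f-25\nu&\ge\tfrac94f+2u+2w,\\
w&=24+20x-71f-22u-86v .
\end{align*}
Eliminating $v$ and $w$ gives $78x+162f-118\nu+40u\ge\frac{503}2$.
The bound for $u$ then gives $32x+38f\le61$.
On the other hand, the first equation gives $24x-15f\ge25$, and Lemma~\ref{rows} gives $2x+4f\ge5$.
Hence
\[
32x+38f\ge11(2x+4f)+\tfrac25(24x-15f)\ge65,
\]
a contradiction.
\end{proof}

\subsection{The groups $B_4$ and $F_4$}

Let $S$ be a fixed surface of type $B_2$, and let $D$ be the sum of its curves of type $B_3$.
Put $u=\av{B_4}$ and $\varepsilon=\av{EH}$.

\begin{lemma}\label{b2}
We have $\lambda=1/2$, $\varepsilon>27/20$, and $u>1/2$.
\end{lemma}

\begin{proof}
Equation \eqref{det} gives $E=(5+9\lambda)H-5D$.
Write $x=2\lambda+\xi$.
Lemma~\ref{rows} and $\varepsilon\ge0$ give $1/2\le\xi\le1$.
Equation \eqref{self} gives $q+\lambda x=2u+12\av{F_4}$.
Substituting this in Lemma~\ref{surface}, we obtain
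\begin{equation}\label{w}
w=5+15\lambda+4\lambda^2+\tfrac{77}6\lambda x-\tfrac{43}6q-\tfrac{23}3u .
\end{equation}
We also have
\begin{equation}\label{EE}
\av{E(E+L)}=25+95\lambda+90\lambda^2-(50+95\lambda)x+25q\ge2u+2w .
\end{equation}
Together these give
\begin{equation}\label{u}
40u\ge(150+362\lambda)x-118q-45-195\lambda-246\lambda^2 .
\end{equation}
Now $4u\le\av{DE}=(5+9\lambda)x-5q$ and $q\le x^2$.
Hence
\[
68\xi^2-100\xi+45-5\lambda-26\lambda^2\ge0 .
\]
For $\lambda\ge1$, the left side is negative at $\xi=1/2$ and at $\xi=1$, hence between them.
So $\lambda=1/2$.
The left side is then negative at $\xi=0.63$ and at $\xi=0.84$.
Thus $3/2\le x<1.63$ or $x>1.84$.

In the first case $\varepsilon=\frac{19}2-5x>27/20$, and \eqref{u} gives $40u\ge331x-118x^2-204>20$.
It remains to exclude $x>1.84$.

Combining \eqref{u} with $2u\le\av{E(E+L)}$ gives $618x^2-2281x+2104\ge0$.
This polynomial is negative at $1.84$ and at $1.88$.
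So $x>1.88$ and $\varepsilon<1/10$.
By the Hodge index theorem, $\av{E(E+L)}\le\varepsilon^2+\varepsilon/2<3/50$.
Equation \eqref{cglobal} gives $\delta\le20$, so $4\delta\av{E(E+L)}<5$.

In the group induced on $S$, the components of $D$ and $E$ have pointwise stabilizers of order $2$.
A point of $D\cap E$ has type $B_4$ or $B_3\times A_1$.
Its stabilizer in this group has order $8$ or $4$, and its local intersection number is $4$ or $1$, respectively.
Hence $2\delta x$, $2\delta\varepsilon$ and $4\delta\av{DE}$ are integers.
Since $E+L=10H-5D$, the nonnegative number $4\delta\av{E(E+L)}$ is a multiple of $5$, so it vanishes.
Then $u=w=0$ by \eqref{EE}, and \eqref{w} and \eqref{EE} give $x=611/323$.
This contradicts $2\delta x\in\ZZ$ and $\delta\le20$.
\end{proof}

\begin{lemma}\label{f4}
Neither $B_4$ nor $F_4$ occurs.
\end{lemma}

\begin{proof}
Otherwise $B_2$ occurs, so $\lambda=1/2$ and Lemma~\ref{b2} applies to every surface of type $B_2$.
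For $m=2,3,4$, put $x_m=z(I_2(m))$ and $s_m=z(I_2(m)\times A_1)$, where $I_2(2)=A_1^2$.
Put $\alpha=z(A_3)$ and $\beta=z(B_3)$.
Lemma~\ref{burnside} and \eqref{cglobal} give
\[
x_2+2x_3+3x_4=\tfrac{45}2,\qquad 2x_3+6x_4=15,\qquad s_2+2s_3+3s_4+6\alpha+15\beta=\tfrac{135}4 .
\]
Intersecting \eqref{det} with $H$ and summing over the surfaces of each type gives
\[
\tfrac{17}2x_2=3s_2+6s_3+12s_4+12\alpha+42\beta,\qquad
9x_3=s_3+12\alpha+24\beta,\qquad
\tfrac{19}2x_4=s_4+15\beta .
\]
Eliminating $x_2,x_3,s_2,\beta$, we obtain
\begin{equation}\label{global}
s_3=\tfrac{63}5x_4-\tfrac{24}5s_4-\tfrac{15}2,\qquad s_3+9\alpha=\tfrac{195}4-\tfrac{57}2x_4 .
\end{equation}

A point with stabilizer $B_4$ lies on six surfaces of type $B_2$ and on sixteen curves of type $A_2\times A_1$.
Lemma~\ref{b2} gives $s_4\ge\frac{27}{20}x_4$ and $6z(B_4)\ge\frac12x_4$.
Summing \eqref{det} over the curves of type $A_2\times A_1$ gives
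\[
\tfrac{19}2s_3\ge16\cdot12\,z(B_4)\ge16x_4 ,
\]
so $s_3\ge\frac53x_4$.
The first equation in \eqref{global} now gives $x_4>1.68$.
The second, with $\alpha\ge0$, gives $x_4<1.62$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $\GG$ does not act freely.
Propositions~\ref{negative} and~\ref{large} give $X=\PP^4$.
By Lemmas~\ref{monomial}, \ref{g32}, \ref{g31}, \ref{h4}, \ref{g29} and~\ref{f4}, the only irreducible groups of rank four that can occur are $A_4$ and $D_4$.
One of them occurs by Lemma~\ref{growth}, so there is a fixed curve of type $A_3$.
Its row in Table~\ref{values} has $\Phi>0$ on $[0,2]$.
This contradicts \eqref{Phi} and Proposition~\ref{half}.
\end{proof}

\end{document}
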